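\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The center of loop space homology, Koszul algebras and Gottlieb groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

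\begin{document}

\begin{abstract}
We show that the radical of the homotopy Lie algebra of a commutative Koszul algebra, over a field of characteristic not two, lies in degrees one and two. This is the Koszul case of conjectures of Jacobsson and Avramov--Halperin. It determines which formal and coformal closed manifolds have a non-nilpotent class of positive degree in their rational Chas--Sullivan algebra. We also prove the F\'elix--Halperin conjecture on Gottlieb groups for coformal spaces, and for classes coming from Lie group actions on arbitrary simply connected finite complexes. For formal spaces we obtain a slightly weaker bound.
\end{abstract}

\maketitle

\section{Introduction}
Berglund and B\"orjeson \cite{BB} computed the Chas--Sullivan algebra \cite{CS} of a highly connected closed $d$-manifold $M$ with $\dim H^*(M)>4$. It is the sum of the ground field and a nilpotent ideal, and the reason is B\o gvad's theorem \cite{Bo} that $H_*(\Omega M)$ has trivial center in that case. For every simply connected closed manifold, the quotient of $H_{*+d}(LM)$ by a nilpotent ideal embeds in the center of $H_*(\Omega M)$ \cite{FTV}. Rationally, this center comes from the finite dimensional ideals of the homotopy Lie algebra.

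For a simply connected finite complex or a local ring, the sum of these ideals is finite dimensional and contains all solvable ideals \cite{FHJLT}. It is called the \emph{radical}. The theorem gives no information on the degrees in which the radical lives, and these are the subject of two conjectures from the 1980s. The first predicts that the center \cite{Ja}, and even the radical \cite{AH}, of the homotopy Lie algebra $\pi^*(R)$ of a local ring lies in degrees $1$ and $2$. We prove it for Koszul algebras.

\begin{theorem}\label{thm:koszul}
Let $L$ be a Koszul Lie superalgebra over a field of characteristic $\ne2$. Every finite dimensional ideal of $L$ is concentrated in weights $1$ and $2$. In particular, if $R$ is a commutative Koszul algebra over such a field, then the radical and the center of $\pi^*(R)$ lie in $\pi^1(R)\oplus\pi^2(R)$.
\end{theorem}

Complete intersections of quadrics show that both weights occur. The theorem has the following consequence for the manifolds to which the method of \cite{BB} applies.

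\begin{theorem}\label{thm:loop}
Let $M$ be a simply connected closed $d$-manifold that is formal and coformal over $\QQ$. The following are equivalent.
\begin{enumerate}
\item The algebra $H_{*+d}(LM;\QQ)$ is not the sum of $\QQ$ and a nilpotent ideal.
\item It contains a non-nilpotent class of positive degree.
\item Either $H^*(M;\QQ)\cong A'\otimes\Lambda(y)$ with $y$ of odd degree, or $H^*(M;\QQ)\cong A'/(f)$ with $f$ a quadratic non-zero-divisor. Here $A'$ is a graded commutative Koszul algebra.
\end{enumerate}
\end{theorem}

The second conjecture concerns the \emph{Gottlieb group} $G_q(X)$, the image of the evaluation map $\pi_q(\operatorname{aut}X)\to\pi_q(X)$. Its elements are central in the homotopy Lie algebra $L_X=\pi_*(\Omega X)\otimes\QQ$. For a simply connected finite complex of dimension $n$, F\'elix and Halperin \cite{FH} proved that $G_q(X)\otimes\QQ=0$ for even $q$. The conjecture is that it also vanishes for all $q\ge2n$ (see \cite{FH} and \cite[\S39]{FHT}).

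\begin{theorem}\label{thm:gottlieb}
Let $X$ be a simply connected space whose rational cohomology is finite dimensional and zero above degree $n$. Let $0\ne\alpha\in\pi_q(X)\otimes\QQ$.
\begin{enumerate}
\item If $X$ is coformal and $\alpha$ lies in the radical of $L_X$, then $q\le2n-1$.
\item If $q$ is odd and $\alpha$ is in the image of the connecting homomorphism of a fibration over $K(\QQ,q+1)$ with fiber $X_\QQ$, then $q\le2n-1$.
\item If $X$ is formal, $q$ is odd and $\alpha$ lies in the radical of $L_X$, then $\sum_i b_i(X)(-t)^i$ is divisible by a cyclotomic polynomial $\Phi_w(t)$ with $w\ge q$. Hence $q=O(n\log\log n)$.
\end{enumerate}
\end{theorem}

The bound $2n-1$ is attained by even spheres. Part (1) proves the F\'elix--Halperin conjecture for coformal spaces. Part (2) shows that for every action of a connected Lie group $\Gamma$ on $X$, the orbit map is zero on $\pi_q\otimes\QQ$ for $q\ge2n$, because $B\Gamma$ is rationally a product of even Eilenberg--Mac Lane spaces.

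The main idea is as follows. A central element $z\in L$ has an Euler class $e$ in the cohomology of $L/z$. If $z$ has large degree, then $e$ cannot be nilpotent. We show that the equation $[x,x]=z$ then has a finite, non-empty set of solutions, and that cohomology distinguishes $x$ from $-x$. The class that does so lies in a degree where the cohomology of $L$ was assumed to vanish.

For rationally elliptic spaces, the bound $2n-1$ is a theorem of Friedlander and Halperin \cite{FrH}. Special cases of the conjecture for rings are treated in \cite{AH}. Central and radical elements of degree $2$ are studied in \cite{Lo,Br}; their relation to regular elements, which appears in Theorem \ref{thm:loop}, is not new. Hilbert series have been used to constrain the ideals and centers of ordinary graded Lie algebras by Weigel \cite{We} and Blumer \cite{Bl}, and the proof of Theorem \ref{thm:gottlieb}(3) is in that spirit. We also borrow Halperin's associated pure differential \cite{Ha} and the variety of self-commuting odd elements \cite{DS}. As far as we know, the three theorems above are new. Example \ref{ex:converse} answers a question left open in \cite[Remark 2.15]{BB}.

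\begin{remark}\label{rem:scope}
We do not prove either conjecture in general. Our arguments for the sharp bounds need $z$ to be central in a chain model, and not only in homology. Theorem \ref{thm:gottlieb}(2) depends on Mathew's theorem on residue fields \cite{Ma}, which is used nowhere else. As in \cite{BB}, we identify the algebra $H_{*+d}(LM)$ with the Hochschild cohomology of $C_*(\Omega M)$.
\end{remark}

\subsection*{Conventions}
The field $\kk$ has characteristic $\ne2$, and it is $\QQ$ whenever spaces are involved. A \emph{Lie algebra} is a Lie superalgebra with a weight grading $L=\bigoplus_{j\ge1}L(j)$, where each $L(j)$ is finite dimensional. In characteristic $3$ we require $[x,[x,x]]=0$ for odd $x$. Parity and weight are independent, and \emph{homogeneous} refers to both. Ideals are spanned by homogeneous elements. Note that an element of top weight in a finite dimensional ideal is central.

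\section{Lie algebra cohomology and coformality}
In this section we fix notation and recall how Lie algebra cohomology is related to Koszul algebras and to spaces.

\subsection{Cochains}
The cochain algebra of $L$ is $C^*(L)=S\otimes E$. Here $S$ is the polynomial algebra on the graded dual of $L_\odd$, and $E$ is the exterior algebra on the graded dual of $L_\even$. It is supercommutative, with the generators of $S$ even and those of $E$ odd. It is bigraded by word length and weight. The differential $d$ is the odd derivation of bidegree $(1,0)$ dual to the bracket. We have
$$H^{i,j}(L)\cong\Ext^{i,j}_{UL}(\kk,\kk),$$
see \cite{May}, and this group vanishes for $j<i$.

We may write $d=\delta+d'$, where $\delta$ lowers the exterior degree by one and $d'$ raises it by one. Then $\delta^2=0$ and $\delta d'+d'\delta=0$. The derivation $\delta$ is $S$-linear. Up to a fixed non-zero scalar, it sends a generator $y\in E^1$ to the quadratic form $x\mapsto y([x,x])$ on $L_\odd$.

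If $x$ is odd and $[x,x]=0$, let $\ev_x\colon C^*(L)\to\kk$ be the algebra homomorphism that kills $E^1$ and evaluates polynomials at $x$. It vanishes on coboundaries.

\begin{definition}
A Lie algebra is \emph{anisotropic} if, over the algebraic closure of $\kk$, every non-zero homogeneous odd element $x$ satisfies $[x,x]\ne0$.
\end{definition}

\begin{lemma}\label{lem:aniso}
If $H^*(L)$ is finite dimensional, then $L$ is anisotropic. In particular, its center is even.
\end{lemma}

\begin{proof}
Extend scalars. The minimal free resolution of $\kk$ over $UL$ is finite. Suppose that $x\ne0$ is odd with $[x,x]=0$. By the Poincar\'e--Birkhoff--Witt theorem, $UL$ is free over the exterior algebra $\Lambda(x)$. But $\kk$ has no finite free resolution over $\Lambda(x)$.
\end{proof}

\subsection{Koszul algebras and spaces}
A Lie algebra is \emph{Koszul} if $H^{i,j}(L)=0$ for $i\ne j$, that is, if $UL$ is a Koszul algebra. Then $H^*(L)$ is generated by $H^{1,1}(L)$, since $C^{i,i}(L)$ is spanned by products of cocycles of weight one. If $R$ is a commutative Koszul algebra, then $U\pi^*(R)=\Ext_R(\kk,\kk)$ is its Koszul dual, so $\pi^*(R)$ is Koszul.

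If $X$ is coformal, its minimal Sullivan model is $C^*(L_X)$. If $X$ is also formal, then $L_X$ has an additional grading by bracket length for which it is Koszul \cite{Be}. Over $\QQ$, the notions of formality and coformality in \cite{BB} agree with the usual ones \cite{Sa}.

It is asked in \cite[Remark 2.15]{BB} whether $X$ must be formal and coformal when $H^*(X)$ and $H_*(\Omega X)$ are Koszul algebras, dual under the homology suspension. The answer is no.

\begin{example}\label{ex:converse}
Let $\mathcal B=(\LL(x,y,s),\ \partial s=[x,y])$, with $|x|=|y|=2$, be the Quillen model of $S^3\times S^3$. Let $\mathcal F=\LL(\alpha,\beta,\gamma)$, with $|\alpha|=|\beta|=2$ and $|\gamma|=1$, be that of $F=S^3\vee S^3\vee S^2$. Let $x$ and $y$ act trivially on $\mathcal F$. Let $s$ act by the derivation that kills $\alpha,\beta$ and sends $\gamma$ to $[\alpha,[\alpha,\beta]]$. Then $\mathcal B\ltimes\mathcal F$ models the total space $X$ of a rational fibration over $S^3\times S^3$ with fiber $F$. Its homology $L_X$ is the product of $\mathcal F$ and the abelian Lie algebra on $x,y$.

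Grade the model by $\ZZ^4$, with the degrees of $x,y,\alpha,\beta$ as a basis and $\gamma$ in degree $(-1,-1,2,1)$. The sixteen basis elements of $H^*(S^3\times S^3)\otimes H^*(F)$ have distinct multidegrees, so the Serre spectral sequence collapses. All products of the classes dual to $\alpha,\beta,\gamma$ vanish, since their multidegrees do not occur. Thus $X$ has the same cohomology algebra, loop space homology algebra and suspension pairing as the formal and coformal space $S^3\times S^3\times F$.

However, the triple bracket $\langle x,y,\gamma\rangle$ contains $\pm[\alpha,[\alpha,\beta]]$, and its indeterminacy lies in $[\gamma,L_X]$. It does not contain zero, so $X$ is not coformal.
\end{example}

\section{Central extensions}
Throughout this section, $z\in L$ is a non-zero even central element of weight $m$, and $G=L/\kk z$. We identify $G_\odd$ with $L_\odd$.

\subsection{The Euler class}
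A homogeneous complement of $\kk z$ gives a decomposition
$$C^*(L)=C^*(G)\otimes\Lambda(\zeta),\qquad d\zeta=e,$$
where $e\in C^{2,m}(G)$ is an even cocycle. Let $f$ be the component of $e$ of exterior degree zero. We scale $\zeta$ so that $[x,x]=f(x)z$ whenever $x$ is odd and $[x,x]\in\kk z$. There is a Gysin sequence
\begin{equation}\label{eq:gysin}
\cdots\to H^{i-2,j-m}(G)\xrightarrow{e}H^{i,j}(G)\to H^{i,j}(L)\xrightarrow{\iota}H^{i-1,j-m}(G)\to\cdots.
\end{equation}
If $\iota=0$, then $e$ is a non-zero-divisor on $H^*(G)$ and $H^*(G)/(e)\cong H^*(L)$.

\subsection{Square roots of a central element}
Assume now that $\kk$ is algebraically closed and that $m\ge3$. Put $a=m/2$ and
$$\Sigma=\{x\in L(a)_\odd : [x,x]=z\},$$
where $L(a)=0$ if $m$ is odd.

Let $\xi_1,\dots,\xi_s$ be linearly independent linear forms on $L(1)_\odd$. They are even cocycles, and their common kernel is an ideal $L'\subseteq L$. The case $s=0$, where $L'=L$, suffices for the topological applications. For positive integers $\nu_1,\dots,\nu_s$, put
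$$C_\nu=C^*(G)/(\xi_1^{\nu_1},\dots,\xi_s^{\nu_s}).$$
If $x\in\Sigma$, then $[x,x]=0$ in $G$ and $x$ has weight at least $2$, so $\ev_x$ is defined on $C_\nu$.

\begin{proposition}\label{prop:key}
Suppose that $L'$ is anisotropic.
\begin{enumerate}
\item If $\Sigma$ is empty, then $e$ is nilpotent in $H^*(C_\nu)$.
\item If $x\in\Sigma$, then $C_\nu$ contains a cocycle $u$ of bidegree $(r,ra)$, with $r$ odd, such that $\ev_x(u)\ne0$.
\end{enumerate}
\end{proposition}

We work in the subalgebra $B=S_0\otimes E_0$ of $C_\nu$ generated by the generators of weight at most $m$. It is closed under $d$ and contains $e$. The algebra $S_0$ is finitely generated and $E_0$ is finite dimensional. Let $I\subseteq S_0$ be the ideal generated by $\delta(E_0^1)$. The next lemma lets us correct an approximate cocycle.

\begin{lemma}\label{lem:AR}
There is an $N$ such that every cocycle in $I^NB$ is the coboundary of an element of $IB$.
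\end{lemma}

\begin{proof}
For $y\in E_0^1$ we have $d\delta y=-\delta d'y\in IB$. Hence each $I^lB$ is closed under $d$.

Let $K\subseteq B$ be the kernel of $\delta$. For $\omega\in K$ we have $\delta(y\omega)=\delta(y)\omega$, so $IK\subseteq\delta B$. By the Artin--Rees lemma, there is a $c\ge1$ such that
$$K\cap I^{l+c}B\subseteq I^{l+1}K\subseteq\delta(I^lB)\qquad\text{for all }l\ge0.$$

Let $\omega\in I^{l+c}B$ be a cocycle, and let $\omega_j$ be its component of lowest exterior degree $j$. The component of $d\omega$ of exterior degree $j-1$ is $\delta\omega_j$, so $\omega_j\in K$. Thus $\omega_j=\delta v$ with $v\in I^lB$ of exterior degree $j+1$. The cocycle $\omega-dv$ lies in $I^lB$ and has only components of exterior degree $>j$. After at most $\dim E_0^1+1$ such steps we reach zero. So we may take $N=1+c(\dim E_0^1+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
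Let $Z$ be the zero set of $I$. Its points are the odd elements $v=v_1+\dots+v_m$, with $v_j\in L'(j)$, such that the components of $[v,v]\in G$ of weight at most $m$ vanish.

Let $v_j$ be the first non-zero component of a point $v\in Z$. The component of $[v,v]$ of weight $2j$ is $[v_j,v_j]$. If $2j<m$, it is non-zero, because $L'$ is anisotropic and $G(2j)=L(2j)$. Therefore $v_j=0$ for all $j<a$. Since $f$ is quadratic of weight $2a$, it follows that
$$f(v)=f(v_a),\qquad [v_a,v_a]=f(v)z\ \text{ in }L.$$
Using anisotropy again, we find that for each $v\in Z$,
\begin{equation}\label{eq:points}
\text{either } v_a=0=f(v),\quad\text{or } v_a=\lambda x' \text{ with } x'\in\Sigma,\ \lambda^2=f(v).
\end{equation}

(1) If $\Sigma$ is empty, then $f$ vanishes on $Z$. By the Nullstellensatz, $f^l=\delta b$ for some $l$ and some $b\in S_0\otimes E_0^1$. Then $e^l-db$ lies in the ideal of $B$ generated by $E_0^1$, which is nilpotent. So the class of $e$ is nilpotent.

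(2) Suppose first that $\kk$ has characteristic $p>0$. Choose a linear form $\xi$ on $L(a)_\odd$ with $\xi(x)\ne0$. Since $p$ is odd, $\xi^p$ is a cocycle of the required kind.

Now let $\kk$ have characteristic zero. The closed cone $\{v\in L(a)_\odd:[v,v]\in\kk z\}$ meets the hypersurface $f=0$ only at the origin. It is therefore a finite union of lines, and $\Sigma$ is finite. The involution $v\mapsto-v$ acts freely on $\Sigma$, so there is an odd function $\Sigma\to\{\pm1\}$. Interpolate it by a polynomial on $L(a)_\odd$, discard the terms of even degree, and multiply the remaining terms by suitable powers of $f$. We obtain $g\in S_0$ of bidegree $(r,ra)$, with $r$ odd, whose values on $\Sigma$ are $\pm1$.

By \eqref{eq:points}, $f^r-g^2$ vanishes on $Z$. Since $e-f$ is nilpotent, some power of $e^r-g^2$ lies in $IB$. Put
$$u_l=\sum_{i=0}^l\binom li\frac{(-1)^i}{2i+1}\,g^{2i+1}e^{r(l-i)}.$$
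This element has bidegree $(r',r'a)$, where $r'=(2l+1)r$ is odd. It satisfies
$$du_l=(e^r-g^2)^l\,dg,\qquad \ev_x(u_l)=\pm\int_0^1(1-t^2)^l\,dt\ne0.$$
For large $l$, Lemma \ref{lem:AR} gives $du_l=du'$ with $u'\in IB$. The ideal $I$ is bigraded, so we may take $u'$ of the same bidegree as $u_l$. Since $\ev_x$ kills $IB$, the cocycle $u=u_l-u'$ has the required properties.
\end{proof}

\section{Koszul algebras}
We now apply Proposition \ref{prop:key} when the cohomology is concentrated on the diagonal.

\subsection{The radical}
\begin{proof}[Proof of Theorem \ref{thm:koszul}]
We may assume that $\kk$ is algebraically closed. It suffices to exclude a non-zero homogeneous central element $z$ of weight $m\ge3$.

Let $\xi_1,\dots,\xi_s$ be a basis for the dual of $L(1)_\odd$, with common kernel $L'$. The supercommutative algebra $H^*(L)$ is generated by $H^{1,1}(L)$, so it is a finite module over $\kk[\xi_1,\dots,\xi_s]$. The $\xi_i$ form a regular sequence of cocycles on $C^*(L)$, with quotient $C^*(L')$. By the long exact sequences, $H^*(L')$ is also a finite module. The $\xi_i$ act trivially on it, so it is finite dimensional. By Lemma \ref{lem:aniso}, $L'$ is anisotropic, and $z\in L'$ is even.

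In \eqref{eq:gysin}, the map $\iota$ sends $H^{i,i}(L)$ to $H^{i-1,i-m}(G)=0$. Hence $e$ is a non-zero-divisor on $H=H^*(G)$, and $H$ is generated by $e$ and $H^{1,1}(G)$. In particular, $H$ is Noetherian.

Call $mi-2j$ the \emph{height} of the bidegree $(i,j)$. Then $e$ has height $0$, while $H^{1,1}(G)$ has height $m-2>0$. So $H$ lies in non-negative heights, and its part of height zero is $\kk[e]$. It follows that
\begin{equation}\label{eq:vanish}
H^{r,ra}(G)=0\qquad\text{for all odd } r.
\end{equation}

We claim that $\Sigma$ is non-empty. Put
$$N_l=H^*\big(C^*(G)/(\xi_1,\dots,\xi_l)\big)[e^{-1}].$$
The module $N_0$ is non-zero and its heights are bounded below. Suppose that $N_{l-1}$ has these two properties. Multiplication by $\xi_l$ raises height, so it is not surjective on $N_{l-1}$. The long exact sequence then shows that $N_l$ has both properties as well. Thus $N_s\ne0$, and Proposition \ref{prop:key}(1) gives an element $x\in\Sigma$.

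Call a cocycle \emph{good} if it has bidegree $(r,ra)$ with $r$ odd and is not killed by $\ev_x$. We show by descending induction on $l$ that $C^*(G)/(\xi_1^{\nu_1},\dots,\xi_l^{\nu_l})$ contains a good cocycle for all choices of exponents. For $l=s$ this is Proposition \ref{prop:key}(2).

For the inductive step, let $D=C^*(G)/(\xi_1^{\nu_1},\dots,\xi_{l-1}^{\nu_{l-1}})$ and $\xi=\xi_l$. The $H$-module $H^*(D)$ is finitely generated, so some power $\xi^c$ kills all its $\xi$-power torsion. Lift a good cocycle of $D/(\xi^{c+1})$ to $u\in D$, and write $du=\xi^{c+1}v$. Since $\xi$ is a non-zero-divisor on $D$, the element $v$ is a cocycle. Its class is torsion, so $\xi^cv=dv'$ for some bihomogeneous $v'$. Then $u-\xi v'$ is a good cocycle of $D$.

For $l=0$ we obtain a good cocycle in $C^*(G)$. It is not a coboundary, and this contradicts \eqref{eq:vanish}.
\end{proof}

\subsection{Homology of the free loop space}
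The following standard lemma passes from $UL$ to $L$.

\begin{lemma}\label{lem:center}
In characteristic zero, every homogeneous element of the graded center of $UL$ lies in $UJ$ for some finite dimensional ideal $J\subseteq L$.
\end{lemma}

\begin{proof}
Symmetrization identifies the $L$-module $UL$ with the sum of the graded symmetric powers of $L$. An invariant symmetric tensor $u\in L^{\otimes k}$ defines an equivariant map $(L^{\otimes(k-1)})^*\to L$ of finite rank. Its image is a finite dimensional ideal $J$, and $u\in J^{\otimes k}$ by symmetry. This ideal is graded for every grading in which $u$ is homogeneous. Now add the ideals obtained for the different $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
Let $A=H^*(M)$, and give $L=L_M$ its Koszul weight grading. By \cite[Theorem 1.2]{BB}, the algebra $H_{*+d}(LM)$ is the homology of $A\otimes UL$ with differential $[\kappa,-]$. Here $\kappa=\sum x_i\otimes u_i$ for dual bases of generators. This homology is graded by the weight in $A$. The part of weight zero is the center $Z(UL)$, and the remaining parts form a nilpotent ideal. So (1) means that $Z(UL)\ne\QQ$, and clearly (2) implies (1).

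Assume (1). By Lemma \ref{lem:center}, $L$ has a non-zero central element $z$, homogeneous in weight and degree. It is even by Lemma \ref{lem:aniso}, and its weight is $1$ or $2$ by Theorem \ref{thm:koszul}. In the first case $\QQ z$ is a direct factor of $L$, so $A\cong H^*(G)\otimes\Lambda(y)$. In the second case $\iota=0$, because $H^{i-1,i-2}(G)=0$. Then $A\cong H^*(G)/(e)$, where $e$ is a non-zero-divisor of bidegree $(2,2)$. In both cases $H^*(G)$ lies on the diagonal, so it is Koszul. This proves (3).

Assume (3). In the first case $M$ is rationally a product with an odd sphere, by formality. In the second case let $G$ be the Lie algebra Koszul dual to $A'$. The class $f$ defines a central extension of $G$ by an even element. The cochain algebra of this extension is quasi-isomorphic to $A'/(f)$, so it is the minimal model of $M$. In either case $L$ has a non-zero even central element. Its powers in $UL$ are non-zero, which proves (2).
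\end{proof}

\begin{remark}
In both cases found above, the Hilbert series of $A$ with respect to weight vanishes at $-1$. For the manifolds of \cite[Theorem 1.1]{BB}, this series is $1+rt+t^2$ with $r\ge3$. Over $\QQ$, we thus recover the triviality of the center used there.
\end{remark}

\section{Degree bounds}
In this section we prove parts (1) and (3) of Theorem \ref{thm:gottlieb}. Part (2) is proved in the appendix.

\subsection{Coformal spaces}
\begin{proof}[Proof of Theorem \ref{thm:gottlieb}(1)]
Let $L=L_X\otimes\CC$, with the degree as weight. Then $H^{i,j}(L)=0$ for $i+j>n$. It suffices to show that a non-zero central element $z$ of degree $m$ satisfies $m\le2n-2$. Since $n\ge2$, we may assume $m\ge3$. By Lemma \ref{lem:aniso}, $L$ is anisotropic and $z$ is even.

If $\iota$ is non-zero on $H^{i,j}(L)$, then $i\ge1$ and $j\ge m$, so $m\le n-1$. Otherwise $e$ is not nilpotent. Proposition \ref{prop:key}, with $s=0$, then shows that $H^{r,ra}(G)\ne0$ for some odd $r$. Take the least such $r$. Then $H^{r-2,ra-m}(G)=0$, so $H^{r,ra}(G)$ injects into $H^{r,ra}(L)$ by \eqref{eq:gysin}. Therefore $n\ge r(1+a)\ge1+m/2$.
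\end{proof}

\subsection{Formal spaces}
For a weight graded super vector space $V$, put
$$\chi_V(t)=\sum_j\big(\dim V(j)_\even-\dim V(j)_\odd\big)t^j.$$

\begin{proof}[Proof of Theorem \ref{thm:gottlieb}(3)]
Since $X$ is formal, it has a Quillen model $\mathcal L=\LL(s^{-1}\widetilde H_*(X))$ with quadratic differential. Give $s^{-1}H_i(X)$ weight $i$. The differential preserves weight, so $L=L_X$ is bigraded. The weight components of the elements of a finite dimensional ideal span another such ideal. Hence some finite dimensional ideal contains a non-zero element $z$ of even degree $q-1$ and of pure weight $w$. Necessarily $w\ge q$.

Represent $z$ by a cycle, and choose a subcomplex $K$ with $\mathcal L(w)=\QQ z\oplus K$. Let $\mathcal N$ be the quotient of $\mathcal L$ by $K$ and by all elements of weight $>w$. Its homology $N$ is a finite dimensional Lie algebra in weights $\le w$, with $N(w)=\QQ z$. The cycle $z$ is central in $U\mathcal N$, and $H_*(U\mathcal N)=UN$.

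Consider the twisted tensor product
$$T=H_*(X)\otimes_\tau U\mathcal N\simeq\QQ\otimes^{\mathbf L}_{U\mathcal L}U\mathcal N.$$
It has a finite filtration whose quotients are free of finite rank over $U\mathcal N$. Since $UN$ is Noetherian, $H_*(T)$ is a finitely generated $UN$-module.

The derivation $\ad z$ is nilpotent on $L$, and hence locally nilpotent on $UL$. So the powers of $z$ form an Ore set in $UL$. The localization $UL[z^{-1}]$ is flat, and $\QQ\otimes_{UL}UL[z^{-1}]=0$. It follows that the Eilenberg--Moore spectral sequence
$$\Tor^{UL}(\QQ,UN[z^{-1}])\Longrightarrow H_*(T)[z^{-1}]$$
is zero. Thus a power of $z$ kills $H_*(T)$, which therefore has a finite filtration by finitely generated $U(N/\QQ z)$-modules.

The Lie algebra $N/\QQ z$ lies in weights $<w$. Apply the Hilbert--Serre theorem to the associated graded modules for the Poincar\'e--Birkhoff--Witt filtration. It shows that $\chi_T=\chi_{H_*(T)}$ is a rational function whose denominator is a product of factors $1-t^j$ with $j<w$. So $\chi_T$ has no pole at a primitive $w$-th root of unity.

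On the other hand, there are integers $c_j$ such that
$$\chi_T(t)=\Big(\sum_ib_i(X)(-t)^i\Big)\chi_{UN}(t),\qquad \chi_{UN}(t)=\frac1{1-t^w}\prod_{j<w}(1-t^j)^{c_j}.$$
Hence $\Phi_w(t)$ divides $\sum_ib_i(X)(-t)^i$. In particular, Euler's function satisfies $\varphi(w)\le n$, which gives $w=O(n\log\log n)$.
\end{proof}

\begin{corollary}
Let $M$ be a simply connected formal closed $d$-manifold, for instance a K\"ahler manifold. If no root of unity is a zero of its Poincar\'e polynomial, then every class of non-zero degree in $H_{*+d}(LM;\QQ)$ is nilpotent.
\end{corollary}

\begin{proof}
By \cite{FTV}, the intersection morphism $H_{*+d}(LM)\to UL_M$ has nilpotent kernel and central image. By Theorem \ref{thm:gottlieb}(3), every finite dimensional ideal $J\subseteq L_M$ is purely odd, so $UJ$ is finite dimensional. Now apply Lemma \ref{lem:center}.
\end{proof}

\section{Appendix: Residue fields and principal fibrations}
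For a general space, the following theorem replaces Proposition \ref{prop:key}. We state it for commutative dgas, which model rational $E_\infty$-rings.

\begin{theorem}[Mathew \cite{Ma}]\label{thm:mathew}
Let $\mathcal R$ be a commutative dga over $\QQ$ whose cohomology has a unit of degree $2$. Suppose that $H^0(\mathcal R)$ is Noetherian and that $H^1(\mathcal R)$ is a finite module over it. For every prime $\mathfrak p\subset H^0(\mathcal R)$, there is a commutative $\mathcal R$-algebra $\mathcal K$ with $H^1(\mathcal K)=0$ such that $H^0(\mathcal R)\to H^0(\mathcal K)$ is the map to the residue field at $\mathfrak p$. It is unique up to equivalence of commutative $\mathcal R$-algebras.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:gottlieb}(2)]
Let $Y$ be the total space, with minimal model $\Lambda V$ over $\CC$. Let $e$ be a cocycle representing the pullback of the fundamental class. The connecting homomorphism is non-zero, so $e$ vanishes on $\pi_{q+1}(Y)$. Thus $e$ is decomposable in $\Lambda V$.

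Write $q+1=2N$, and suppose that $q\ge2n$. The Serre spectral sequence collapses, so $H^*(Y;\CC)\cong H^*(X;\CC)\otimes\CC[e]$ as a $\CC[e]$-module. In particular, $H^j(Y)=0$ for $n<j\le2n$. Hence all classes in degrees $1,\dots,n$ are nilpotent. Put
$$\mathcal R=\Lambda V\otimes\CC[t^{\pm1}]\otimes\Lambda(y),\qquad |t|=2,\quad dy=e-t^N.$$
Its cohomology is $H^*(Y;\CC)\otimes_{\CC[e]}\CC[t^{\pm1}]$. This is finite dimensional in each degree, and $H^0(\mathcal R)$ is local with residue field $\CC$.

For the algebra $\mathcal K$ of Theorem \ref{thm:mathew}, the map $\CC[t^{\pm1}]\to\mathcal K$ is a quasi-isomorphism. So there is exactly one homotopy class of $\CC[t^{\pm1}]$-algebra maps $\mathcal R\to\CC[t^{\pm1}]$. Since $\mathcal R$ is cofibrant over $\CC[t^{\pm1}]$, there is a dga map
$$p\colon\Lambda V\to\CC[t^{\pm1}],\qquad p(e)=t^N,$$
and any two such maps are homotopic.

Let $j$ be the least degree with $p(V^j)\ne0$. It is even, and $j<2N$ because $e$ is decomposable. Let $p'$ be the composite of $p$ with $t\mapsto\omega t$, where $\omega$ is a primitive $N$-th root of unity. Then $p'(e)=t^N$, so there is a homotopy
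$$h\colon\Lambda V\to\CC[t^{\pm1}]\otimes\Lambda(s,ds)$$
from $p$ to $p'$.

We show by induction on degree that $h(v)\equiv p(v)$ modulo $ds$ for $v\in V^{\le j}$. By minimality, $dv$ is a sum of products of at least two generators of lower degree. By induction, $h$ sends these generators into the square-zero ideal $(ds)$. So $dh(v)=0$, and the component of $h(v)$ without $ds$ is constant in $s$, as claimed.

It follows that $p=p'$ on $V^j$, so $\omega^{j/2}=1$. This contradicts $0<j/2<N$.
\end{proof}

\end{document}
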